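\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathfrak A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Gaussian Gabor Frames near the Critical Density\\ in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Gaussian Gabor systems in $L^2(\R^d)$, or equivalently sampling
in the Fock space on $\C^d$. For every symplectic lattice $\Lambda$ we show
that $a\Lambda$ gives a frame if and only if $a<1$. As $a\uparrow1$, the
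condition number is of exact order $(1-a)^{-m}$, where $m$ is the largest
multiplicity of a point on the theta divisor of $\C^d/\Lambda$. We also show
that a Gaussian Gabor frame of density $1+\delta$, over an arbitrary set, has
condition number at least $1/(e\delta)$. It follows that in each dimension
the best possible condition number is of order $1/\delta$, and that generic
symplectic lattices attain this order.
\end{abstract}

\section{Introduction}

A Gaussian Gabor system consists of the time-frequency shifts of a Gaussian
along a set $\Gamma\subset\R^{2d}$. For $d=1$ these systems are well
understood. By the theorem of Lyubarskii \cite{Ly} and Seip--Wallst\'en
\cite{Se,SW}, a lattice gives a frame exactly when its density exceeds one.
Borichev, Gr\"ochenig and Lyubarskii \cite{BGL} proved that the square lattice
of density $1+\delta$ has condition number of order $1/\delta$.

For $d\ge2$ a density greater than one is still necessary \cite{AFK,GHOR},
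but it is not sufficient, and deciding which lattices give frames is a
well-known open problem \cite{Gr3,Gr4}. The results of \cite{Gr3,GL} concern
lattices with a product or triangular structure, for which one-variable
methods are available. Luef and Wang \cite{LW} brought in K\"ahler geometry
and gave a criterion in terms of Seshadri constants. For $d\ge2$ their
criterion requires a density bounded away from one. Stability near the critical
density is also in question. Products of one-dimensional square lattices of
total density $1+\delta$ have condition number at least of order
$\delta^{-d}$. In finite-dimensional spaces, the general theorem of Batson,
Spielman and Srivastava \cite{BSS} gives weighted frames of redundancy
$1+\delta$ and condition number $O(\delta^{-2})$.

This paper has two aims. The first is to extend the theorems of
Lyubarskii--Seip--Wallst\'en and of \cite{BGL} to all multiples of symplectic
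lattices in all dimensions. The second is to find the optimal order of the
condition number among all sets of density $1+\delta$. To our knowledge
neither was known for $d\ge2$.

We outline the results. A symplectic lattice $\Lambda\subset\C^d$ makes
$\C^d/\Lambda$ a principally polarized abelian variety. Let $m(\Lambda)$ be the
largest order of vanishing of its theta function. We prove that $a\Lambda$
gives a frame for all $a<1$, and that its optimal frame bounds satisfy
\[
A(a\Lambda)\asymp(1-a)^{m(\Lambda)},\qquad B(a\Lambda)\asymp1
\qquad(a\uparrow1)
\]
(Theorem \ref{thm:lattice}). In particular \emph{every} Gaussian window, with
any complex quadratic form, gives a frame over
$\alpha\Z^d\times\beta\Z^d$ when $\alpha\beta<1$ (Corollary
\ref{cor:window}). We then prove the inequality $D^-\ge1+A/(eB)$ for the
density of an arbitrary Gaussian frame (Theorem \ref{thm:gap}). A generic theta
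divisor is smooth, so the optimal order is $1/\delta$ (Corollary
\ref{cor:optimal}).

For the lattice theorem we factor the Gram matrix of the adjoint lattice as an
entrywise product. One factor is the critical Gram matrix, whose symbol is the
squared norm of the theta function. The other yields a density on the torus
whose logarithm is plurisubharmonic up to a quadratic term. Such a density
cannot concentrate near the theta divisor. The proof of the density inequality
combines the commutator idea of Battle \cite{Ba} with the trace per unit volume
used for Chern numbers in \cite{BES}.

Section \ref{sec:pre} recalls the definitions and the known facts that we use.
The results are stated in Section \ref{sec:res} and proved in Section
\ref{sec:pr}. Section \ref{sec:conc} describes what remains open, and the
Appendix gives examples.

\section{Preliminaries}\label{sec:pre}
\subsection{Frames in the Fock Space}

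For $z,w\in\C^d$ put $\ip zw=\sum_jz_j\bar w_j$ and
$\sigma(z,w)=\operatorname{Im}\ip zw$. The Fock space $\F$ consists of the
entire functions on $\C^d$ with
$\|f\|^2=\int|f(z)|^2e^{-\pi|z|^2}dz<\infty$, where $dz$ is Lebesgue measure.
The operators
\[
W_wf(z)=e^{\pi\ip zw-\pi|w|^2/2}f(z-w)
\]
are unitary on $\F$ and satisfy $W_wW_v=e^{i\pi\sigma(v,w)}W_{w+v}$. The unit
vectors $k_w=W_w1$ satisfy
\begin{equation}\label{eq:gram}
\ip f{k_w}=f(w)e^{-\pi|w|^2/2},\qquad
\ip{k_w}{k_v}=e^{\pi\ip vw-\pi|w|^2/2-\pi|v|^2/2}.
\end{equation}

\begin{define}
For a countable set $\Gamma\subset\C^d$, let $A(\Gamma)$ and $B(\Gamma)$ be the
infimum and the supremum of $\sum_{\gamma\in\Gamma}|\ip f{k_\gamma}|^2$ over
unit vectors $f\in\F$. We say that $\Gamma$ \emph{gives a frame} if
$0<A(\Gamma)\le B(\Gamma)<\infty$. Its \emph{condition number} is then
$B(\Gamma)/A(\Gamma)$. Its lower density is
\[
D^-(\Gamma)=\liminf_{r\to\infty}\ \inf_{z\in\C^d}
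\frac{\#\{\gamma\in\Gamma:|\gamma-z|<r\}}{\operatorname{vol}\{|w|<r\}}.
\]
\end{define}

Let $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$. The Bargmann transform is a unitary map
from $L^2(\R^d)$ onto $\F$. It sends $e^{2\pi i\xi\cdot t}\varphi(t-x)$ to a
unimodular multiple of $k_{x-i\xi}$ \cite{Gr1}. Thus the definition above is
that of a Gaussian Gabor frame.

The \emph{adjoint} of a lattice $\Gamma$ is
$\Gamma^\circ=\{z:\sigma(z,\gamma)\in\Z\text{ for all }\gamma\in\Gamma\}$.
We use two known results, stated here in the Fock model. The first is the
duality principle of Janssen and Ron--Shen; for general lattices see
\cite{JL}.

\begin{thm}\label{thm:dual}
Let $\Gamma$ be a lattice of covolume $v$. Then $vA(\Gamma)$ and $vB(\Gamma)$
are the infimum and the supremum of
$\|\sum_{\gamma\in\Gamma^\circ}c_\gamma k_\gamma\|^2$ over finitely supported
$c$ with $\sum|c_\gamma|^2=1$.
\end{thm}

The second is Wiener's lemma for pseudodifferential operators \cite{Be,Gr2}.

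\begin{thm}\label{thm:wiener}
Let $S$ be a bounded invertible operator on $\F$. Suppose that
$|\ip{Sk_w}{k_v}|\le C_N(1+|w-v|)^{-N}$ for every $N$. Then $S^{-1}$ satisfies
estimates of the same form.
\end{thm}

\subsection{Symplectic Lattices and Theta Functions}

A lattice $\Lambda\subset\C^d$ is \emph{symplectic} if $\Lambda^\circ=\Lambda$.
Equivalently, it is the image of $\Z^d+i\Z^d$ under a real linear map
preserving $\sigma$. Its covolume is one. We write $\X=\C^d/\Lambda$.

Fix a basis $(e_j)$ of $\Lambda$ and define
$\chi(\sum n_je_j)=(-1)^{\sum_{i<j}n_in_j\sigma(e_i,e_j)}$. Then
\begin{equation}\label{eq:chi}
\chi(\lambda+\mu)=\chi(\lambda)\chi(\mu)e^{i\pi\sigma(\lambda,\mu)},
\qquad\chi(-\lambda)=\chi(\lambda).
\end{equation}
So $\lambda\mapsto\chi(\lambda)W_\lambda$ is an action of $\Lambda$ on entire
functions. The invariant functions form a space of dimension one
\cite[Chapter 3]{BL}. Let $\theta$ span this space. The function
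\[
\rho(u)=|\theta(u)|^2e^{-\pi|u|^2}
\]
is $\Lambda$-periodic, and we normalize $\theta$ by $\int_\X\rho=1$. The zero
divisor of $\theta$ in $\X$ is the \emph{theta divisor}. It is nonempty, and
another choice of $\chi$ only translates it.

\begin{define}
The number $m(\Lambda)$ is the largest order of vanishing of $\theta$ at a
point of $\C^d$.
\end{define}

Thus $m(\Lambda)=1$ exactly when the theta divisor is smooth. After a complex
linear change of coordinates, every principally polarized abelian variety has
the form $\C^d/\Lambda$ with $\Lambda$ symplectic. A generic one has a smooth
theta divisor \cite{AM}.

We need the classical Fourier expansion
\begin{equation}\label{eq:fourier}
\rho(u)=\sum_{\lambda\in\Lambda}\chi(\lambda)e^{-\pi|\lambda|^2/2}
e^{2\pi i\sigma(u,\lambda)}.
\end{equation}
To verify it, consider
\[
\Theta(z,w)=\sum_{\lambda\in\Lambda}\chi(\lambda)
e^{\pi\ip zw+\pi\ip z\lambda-\pi\ip\lambda w-\pi|\lambda|^2/2}.
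\]
As a function of $z$ this is the sum of the orbit of $e^{\pi\ip zw}$, so it is
invariant. Replacing $\lambda$ by $-\lambda$ gives
$\Theta(z,w)=\overline{\Theta(w,z)}$. Hence
$\Theta(z,w)=c\,\theta(z)\overline{\theta(w)}$ for a constant $c$. The right
side of \eqref{eq:fourier} equals $\Theta(u,u)e^{-\pi|u|^2}$ and has mean one,
so $c=1$.

\section{Results}\label{sec:res}
\subsection{Frames over Symplectic Lattices}

For a positive definite Hermitian matrix $H$, let
\[
p_H(w)=(\det H)^{-1}e^{-\pi\ip{H^{-1}w}w}.
\]
This is a probability density on $\C^d$. The function $\log\rho$ is integrable
on $\X$, so the convolution $p_H*\log\rho$ is continuous and finite. We begin
with explicit bounds for any strict complex contraction of a symplectic
lattice.

\begin{prop}\label{prop:contraction}
Let $\Lambda$ be symplectic and let $T\in GL_d(\C)$ have operator norm
$\|T\|<1$. Put $H=(T^*T)^{-1}-I$. Then $T\Lambda$ gives a frame, and
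\begin{align*}
|\det T|^2A(T\Lambda)&\ge\exp\Big(-d+\min_\X\,(p_H*\log\rho)\Big),\\
1\le|\det T|^2B(T\Lambda)&\le\max_\X\rho .
\end{align*}
\end{prop}

Our main result on lattices is the following.

\begin{thm}\label{thm:lattice}
Let $\Lambda\subset\C^d$ be a symplectic lattice and let $a>0$. Then $a\Lambda$
gives a frame if and only if $a<1$. There is a constant $C=C(\Lambda)$ such
that, for $1/2\le a<1$,
\[
C^{-1}(1-a)^{m(\Lambda)}\le A(a\Lambda)\le C(1-a)^{m(\Lambda)},
\qquad 1\le B(a\Lambda)\le C.
\]
\end{thm}

\begin{cor}\label{cor:window}
Let $g(t)=e^{-\pi t\cdot Mt}$ on $\R^d$, where $M$ is a complex symmetric
matrix with positive definite real part. Let $\alpha,\beta>0$. The functions
$e^{2\pi i\beta n\cdot t}g(t-\alpha j)$, $j,n\in\Z^d$, form a frame of
$L^2(\R^d)$ if and only if $\alpha\beta<1$.
\end{cor}

\begin{proof}
Up to a constant factor, $g$ is the image of $\varphi$ under a metaplectic
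operator \cite[Chapter 4]{Fo}. Up to phases and this factor, the system is
therefore unitarily equivalent to the system of $\varphi$ over a symplectic
image of $\alpha\Z^d\times\beta\Z^d$. That image is $\sqrt{\alpha\beta}$ times
a symplectic lattice, and Theorem \ref{thm:lattice} applies.
\end{proof}

\subsection{The Optimal Condition Number}

The next theorem makes no assumption on the structure of the set.

\begin{thm}\label{thm:gap}
If $\Gamma\subset\C^d$ gives a frame, then
\[
D^-(\Gamma)\ge1+\frac1e\,\frac{A(\Gamma)}{B(\Gamma)}.
\]
\end{thm}

Let $\kappa_d(\delta)$ be the infimum of the condition numbers of all sets
$\Gamma\subset\C^d$ that give a frame and satisfy $D^-(\Gamma)\le1+\delta$.

\begin{cor}\label{cor:optimal}
For each $d\ge1$ there is a constant $C_d$ such that
\[
\frac1{e\delta}\le\kappa_d(\delta)\le\frac{C_d}\delta,\qquad0<\delta\le1.
\]
The multiples of a symplectic lattice attain the order $1/\delta$ if and only
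if its theta divisor is smooth.
\end{cor}

\begin{proof}
The lower bound is Theorem \ref{thm:gap}. If $a=(1+\delta)^{-1/(2d)}$, then
$a\Lambda$ has density $1+\delta$, and $1-a$ is comparable to $\delta/d$. By
Theorem \ref{thm:lattice}, the condition number of $a\Lambda$ is of order
$\delta^{-m(\Lambda)}$. Lattices with $m(\Lambda)=1$ exist in every dimension
\cite{AM}.
\end{proof}

\section{Proofs}\label{sec:pr}

We first prove the explicit lattice bounds and then estimate them as
$a\uparrow1$. The proof of Theorem \ref{thm:gap} comes last and is independent
of the rest.

\subsection{Proof of Proposition \ref{prop:contraction}}

The adjoint of $T\Lambda$ is $R\Lambda$, where $R=(T^*)^{-1}$. Note that
$R^*R=I+H$ and that $H$ is positive definite. For $c\in\ell^1(\Lambda)$ define
the periodic function
\begin{equation}\label{eq:Phi}
\Phi_c(u)=\Big\|\sum_{\lambda\in\Lambda}c_\lambda\chi(\lambda)
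e^{2\pi i\sigma(u,\lambda)}k_{H^{1/2}\lambda}\Big\|^2.
\end{equation}

\begin{lem}\label{lem:factor}
For $c\in\ell^1(\Lambda)$ we have
\[
\sum_\lambda|c_\lambda|^2=\int_\X\Phi_c,\qquad
\Big\|\sum_\lambda c_\lambda k_{R\lambda}\Big\|^2=\int_\X\rho\,\Phi_c .
\]
\end{lem}

\begin{proof}
The first identity is the orthonormality of the characters
$e^{2\pi i\sigma(\cdot,\lambda)}$ of $\X$. Since $R^*R=I+H$, formula
\eqref{eq:gram} gives
\[
\ip{k_{R\lambda}}{k_{R\mu}}
=\ip{k_\lambda}{k_\mu}\,\ip{k_{H^{1/2}\lambda}}{k_{H^{1/2}\mu}}.
\]
By \eqref{eq:gram}, \eqref{eq:chi} and \eqref{eq:fourier},
\[
\ip{k_\lambda}{k_\mu}
=e^{i\pi\sigma(\mu,\lambda)}e^{-\pi|\lambda-\mu|^2/2}
=\chi(\lambda)\chi(\mu)\int_\X\rho(u)e^{2\pi i\sigma(u,\lambda-\mu)}du.
\]
Insert this in the previous formula, multiply by $c_\lambda\bar c_\mu$, and sum
over $\lambda$ and $\mu$.
\end{proof}

The following is the key observation.

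\begin{lem}\label{lem:psh}
Let $c\ne0$ be finitely supported. Then $\log\Phi_c$ is integrable on $\X$, and
\[
\log\Phi_c\le d+p_H*\log\Phi_c .
\]
\end{lem}

\begin{proof}
Put $q(u)=\ip{H^{-1}u}u$ and
$b_\lambda=c_\lambda\chi(\lambda)e^{-\pi\ip{H\lambda}\lambda/2}$. We have
$2i\sigma(u,\lambda)=\ip u\lambda-\ip\lambda u$. Hence the value at $z$ of the
function inside the norm in \eqref{eq:Phi} is
\[
\sum_\lambda b_\lambda e^{\pi\ip v\lambda-\pi\ip\lambda u},
\qquad\text{where }v=u+H^{1/2}z.
\]
We take $v$ as the variable of integration. Then $|z|^2=q(v-u)$, and
\[
e^{-\pi q(v-u)}=e^{-\pi q(u)}e^{-\pi q(v)}\big|e^{\pi\ip{H^{-1}u}v}\big|^2.
\]
Conjugating the sum, we obtain
\[
\Phi_c(u)e^{\pi q(u)}=\int_{\C^d}\Big|e^{\pi\ip{H^{-1}u}v}
\sum_\lambda\bar b_\lambda e^{\pi\ip\lambda v-\pi\ip u\lambda}\Big|^2
p_H(v)\,dv.
\]
The expression inside the modulus is a holomorphic function of $u$ with values
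in $L^2(p_H)$. The logarithm of the norm of such a function is
plurisubharmonic. Thus $\psi=\log\Phi_c+\pi q$ is plurisubharmonic. It is not
identically $-\infty$ by Lemma \ref{lem:factor}, so it is locally integrable.

The density $p_H$ is invariant under $w\mapsto e^{i\alpha}w$, and therefore
$\psi\le p_H*\psi$. The assertion follows because $p_H*(\pi q)=\pi q+d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contraction}]
Let $\ell=\min_\X(p_H*\log\rho)$, and let $c\neq0$ be finitely supported. By
Lemma \ref{lem:psh} and Jensen's inequality,
\[
\log\Phi_c\le d-p_H*\log\rho+p_H*\log(\rho\,\Phi_c)
\le d-\ell+\log\big(p_H*(\rho\,\Phi_c)\big).
\]
Exponentiating and integrating over $\X$ gives
$\int_\X\Phi_c\le e^{d-\ell}\int_\X\rho\,\Phi_c$. By Lemma \ref{lem:factor},
\[
e^{\ell-d}\sum_\lambda|c_\lambda|^2
\le\Big\|\sum_\lambda c_\lambda k_{R\lambda}\Big\|^2
\le\max_\X\rho\,\sum_\lambda|c_\lambda|^2.
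\]
When $c$ is supported at a single point, the middle term equals
$\sum|c_\lambda|^2$. The covolume of $T\Lambda$ is $|\det T|^2$, so Theorem
\ref{thm:dual} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}

We now take $T=aI$. Then $H=hI$ with $h=a^{-2}-1$, and we write $p_h$ for
$p_H$. For $1/2\le a<1$ we have $0<h\le3$, and $h$ is comparable to $1-a$. Put
$m=m(\Lambda)$. In this subsection the constants $C$ depend only on $\Lambda$.

\begin{lem}\label{lem:lower}
For $0<h\le3$ we have $p_h*\log\rho\ge m\log h-C$ on $\X$.
\end{lem}

\begin{proof}
Let $K\subset\C^d$ be a compact set that projects onto $\X$. Let $N(u,r)$ be
the mean of $\log|\theta|^2$ over the sphere with centre $u$ and radius $r$.

Suppose that $\theta$ vanishes to order $n$ at $u_0\in K$, where $0\le n\le m$.
After a unitary change of coordinates, the Weierstrass preparation theorem gives
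\[
\theta(z)=\varepsilon(z)\prod_{j=1}^n\big(z_1-\zeta_j(z_2,\dots,z_d)\big)
\]
near $u_0$, with $|\varepsilon|$ bounded below. For all $x,w_1\in\C$,
\[
\frac1{2\pi}\int_0^{2\pi}\log|x+e^{i\alpha}w_1|\,d\alpha\ge\log|w_1|.
\]
The sphere $|w|=r$ is invariant under rotations of the first coordinate.
Consequently $N(u,r)\ge n\log r^2-C\ge m\log r^2-C$ for $u$ near $u_0$ and all
small $r$.

The set $K$ is compact, and $N(u,r)$ is nondecreasing in $r$. So there is
$r_0>0$ such that
\[
N(u,r)\ge m\log\min(r^2,r_0^2)-C,\qquad u\in K,\ r>0.
\]
For $h\le3$ we have $\min(h|w|^2,r_0^2)\ge h\min(|w|^2,r_0^2/3)$. Therefore,
for $u\in K$,
\[
(p_h*\log\rho)(u)=\int N(u,\sqrt h\,|w|)\,p_1(w)\,dw-\pi|u|^2-dh
\ge m\log h-C. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:upper}
For $0<h\le3$ there is a nonzero $c\in\ell^1(\Lambda)$ such that
\[
\int_\X\rho\,\Phi_c\le Ch^m\sum_\lambda|c_\lambda|^2.
\]
\end{lem}

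\begin{proof}
Let $\theta$ vanish to order $m$ at $u_0$. Since $\rho$ is bounded,
$\rho(u_0+w)\le C|w|^{2m}$ for all $w\in\C^d$. Take
\[
c_\lambda=\chi(\lambda)e^{-2\pi i\sigma(u_0,\lambda)}e^{-\pi h|\lambda|^2/2}.
\]
Because $\Lambda^\circ=\Lambda$, the Poisson summation formula reads
\[
\sum_{\lambda\in\Lambda}\phi(\lambda)
=\sum_{\nu\in\Lambda}\int\phi(x)e^{2\pi i\sigma(\nu,x)}dx.
\]
It gives $\sum|c_\lambda|^2=h^{-d}\sum_\nu e^{-\pi|\nu|^2/h}\ge h^{-d}$. We
also apply it together with the Gaussian integral
\[
\int e^{-\pi h|x|^2+\pi\ip vx-\pi\ip xw}dx=h^{-d}e^{-\pi\ip vw/h}.
\]
For $u=u_0+w$, this shows that the function inside the norm in \eqref{eq:Phi}
is
\[
\sum_{\lambda}e^{-\pi h|\lambda|^2+\pi\ip{w+\sqrt hz}\lambda-\pi\ip\lambda w}
=h^{-d}\sum_{\nu\in\Lambda}e^{-\pi|w+\nu|^2/(2h)}\,k_{-(w+\nu)/\sqrt h}(z).
\]
The sum $\sum_\nu e^{-\pi|w+\nu|^2/(2h)}$ is bounded uniformly in $w$ and in
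$h\le3$. The triangle inequality therefore yields
\[
\Phi_c(u_0+w)\le Ch^{-2d}\sum_{\nu\in\Lambda}e^{-\pi|w+\nu|^2/(2h)}.
\]
Unfolding the integral over $\X$, we find
\[
\int_\X\rho\,\Phi_c\le Ch^{-2d}\int_{\C^d}|w|^{2m}e^{-\pi|w|^2/(2h)}dw
\le Ch^{m-d}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
For $a<1$, Proposition \ref{prop:contraction} shows that $a\Lambda$ gives a
frame, and it gives the bounds on $B(a\Lambda)$. Together with Lemma
\ref{lem:lower} it gives $A(a\Lambda)\ge h^m/C$. For the reverse inequality,
truncate the sequence of Lemma \ref{lem:upper}, and apply Lemma
\ref{lem:factor} and Theorem \ref{thm:dual}. If $a\ge1$, the density of
$a\Lambda$ is at most one, so $a\Lambda$ gives no frame by Theorem
\ref{thm:gap}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Suppose that $\Gamma$ gives a frame, and write $A=A(\Gamma)$, $B=B(\Gamma)$.
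Testing the upper bound on the vectors $k_z$ shows that the number of points of
$\Gamma$ in a unit ball is uniformly bounded. Define
$V,E:\F\to\ell^2(\Gamma)$ by
\[
(Vf)_\gamma=\ip f{k_\gamma},\qquad(Ef)_\gamma=\ip f{W_\gamma z_1},
\]
where $z_1$ is the first coordinate function. Put
\[
S=V^*V,\qquad P=VS^{-1}V^*,\qquad Q=I-P.
\]
Then $S\ge AI$, and $Q$ is the orthogonal projection onto the complement of the
range of $V$.

\begin{lem}\label{lem:E}
We have $\|E\|^2\le eB/\pi$.
\end{lem}

\begin{proof}
Let $w(\alpha)=(\pi^{-1/2}e^{i\alpha},0,\dots,0)$. The Taylor expansion of
$k_{w(\alpha)}$ shows that
\[
z_1=\sqrt{e/\pi}\;\frac1{2\pi}\int_0^{2\pi}e^{i\alpha}k_{w(\alpha)}\,d\alpha .
\]
For each $w$ we have $|\ip f{W_\gamma k_w}|=|\ip{W_{-w}f}{k_\gamma}|$. As a
sequence in $\gamma$, this has $\ell^2$ norm at most $\sqrt B\,\|f\|$.
Minkowski's inequality completes the proof.
\end{proof}

Next we introduce a trace per unit volume. Let $\mathcal M$ be the disjoint
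union of $\C^d$, with Lebesgue measure, and $\Gamma$, with counting measure. In
$\F\oplus\ell^2(\Gamma)$ put $e_x=k_x$ for $x$ in the first part of
$\mathcal M$, and $e_x=\delta_x$ for $x$ in the second. Then
\[
\ip fg=\int_{\mathcal M}\ip f{e_x}\ip{e_x}g\,dx.
\]
Let $\A$ be the set of bounded operators $U$ on $\F\oplus\ell^2(\Gamma)$ such
that
\[
|\ip{Ue_x}{e_y}|\le C_N(1+|x-y|)^{-N}\quad\text{for every }N.
\]
It is a $*$-algebra. Operators between the two summands are extended by zero.
With this convention $\A$ contains $V$, $E$ and $S$. By Theorem
\ref{thm:wiener} it also contains $S^{-1}$, $P$ and $Q$.

Choose balls $D_n\subset\C^d$ whose radii tend to infinity and such that
$\#(\Gamma\cap D_n)/\operatorname{vol}D_n\to D^-(\Gamma)$. Define
\[
\tau_n(U)=\frac1{\operatorname{vol}D_n}
\int_{\{x\in\mathcal M:\,x\in D_n\}}\ip{Ue_x}{e_x}\,dx.
\]
These functionals are positive, and $\tau_n(I_\F)=1$. Moreover,
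\begin{equation}\label{eq:trace}
\tau_n(UU')-\tau_n(U'U)\longrightarrow0,\qquad U,U'\in\A.
\end{equation}
Indeed, in the double integral that represents this difference, the pairs with
both points in $D_n$ cancel. The other pairs have one point inside $D_n$ and
one outside. By the decay of the kernels they contribute
$o(\operatorname{vol}D_n)$. In particular $\tau_n(P)=\tau_n(S^{-1}V^*V)+o(1)$
tends to one, and so
\begin{equation}\label{eq:Q}
\tau_n(Q)\longrightarrow D^-(\Gamma)-1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
On $\F$, let $\mathsf b=\pi^{-1}\partial/\partial z_1$. Its adjoint
$\mathsf b^*$ is multiplication by $z_1$, and
$[\mathsf b,\mathsf b^*]=\pi^{-1}I$. On $\ell^2(\Gamma)$, let $M$ be
multiplication by the first coordinate $\gamma_1$. We compute on the vectors
$f$ for which $\ip f{e_x}$ decays faster than every power of $|x|$. This space
is preserved by $\mathsf b$, $\mathsf b^*$, $M$, $M^*$ and $\A$.

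Since $\ip f{W_\gamma z_1}=\pi^{-1}\partial_1(W_{-\gamma}f)(0)$, we have
\begin{equation}\label{eq:intertwine}
V\mathsf b^*=MV,\qquad V\mathsf b=M^*V+E.
\end{equation}
Put $U=S^{-1}V^*E$, which belongs to $\A$, and $Y=\mathsf b-U$. By
\eqref{eq:intertwine},
\[
Y=S^{-1}V^*M^*V,\qquad\mathsf b^*=S^{-1}V^*MV,\qquad QM^*V=-QE.
\]
It follows that $Y\mathsf b^*=S^{-1}V^*M^*MV$ and
$\mathsf b^*Y=S^{-1}V^*MPM^*V$. As $M$ commutes with $M^*$, we obtain
\begin{equation}\label{eq:comm}
\pi^{-1}I-[U,\mathsf b^*]=[Y,\mathsf b^*]
=S^{-1}V^*MQM^*V=S^{-1}E^*QE.
\end{equation}

The function $\widetilde U(w)=\ip{Uk_w}{k_w}$ is smooth and bounded.
Differentiating it gives
\[
\ip{[U,\mathsf b^*]k_w}{k_w}
=\frac1\pi\frac{\partial\widetilde U}{\partial\bar w_1}(w).
\]
By the divergence theorem, the average of this function over $D_n$ tends to
zero. We apply $\tau_n$ to \eqref{eq:comm} and use \eqref{eq:trace}:
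\[
\frac1\pi=\lim_{n\to\infty}\tau_n(S^{-1}E^*QE)
=\lim_{n\to\infty}\tau_n(QES^{-1}E^*Q).
\]
By Lemma \ref{lem:E}, $0\le QES^{-1}E^*Q\le\frac{eB}{\pi A}\,Q$. Hence
\eqref{eq:Q} gives
\[
\frac1\pi\le\frac{eB}{\pi A}\big(D^-(\Gamma)-1\big),
\]
which is the assertion.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

We close with some questions that this paper does not answer.

First, we have not characterized all lattices that give Gaussian frames. The
factorization in Lemma \ref{lem:factor} uses a polarization of the complex
torus, and a general complex torus of dimension $d\ge2$ has none. For polarized
tori there is an algebraic notion that appears closely related, the
basepoint-freeness threshold of Jiang and Pareschi \cite{JP}. It equals one for
principal polarizations, in agreement with the threshold in Theorem
\ref{thm:lattice}. We do not use their theory, but it suggests what the answer
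might be for other polarizations.

Second, Corollary \ref{cor:optimal} determines the order of $\kappa_d(\delta)$
only for fixed $d$. We do not know the best constant, its dependence on $d$, or
the lattices that attain it.

Third, the Fock space is the local model for sections of high powers of a
positive line bundle. We expect that the optimal condition number for sampling
such sections at redundancy $1+\delta$ is also of order $1/\delta$, in the
limit of high powers. This is not proved here.

\appendix
\section{Appendix}

We list some values of the exponent in Theorem \ref{thm:lattice}. Let $\Omega$
be a complex symmetric $d\times d$ matrix whose imaginary part is positive
definite. Then
\[
\Lambda_\Omega=(\operatorname{Im}\Omega)^{-1/2}(\Z^d+\Omega\Z^d)
\]
is symplectic. The number $m(\Lambda_\Omega)$ is the largest order of vanishing
of the Riemann theta function
$\sum_{n\in\Z^d}e^{\pi i\,n\cdot\Omega n+2\pi i\,n\cdot z}$.

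(a) If $\Omega$ is diagonal, this function is a product of $d$ factors with
simple zeros, so $m=d$. This recovers the order $\delta^{-d}$ for product
lattices. In general $m\le d$ by a theorem of Koll\'ar \cite{Ko}, with equality
only for products of elliptic curves \cite{SV}. Thus, among symplectic lattices,
the product lattices have the worst exponent.

(b) If $\Omega$ is a period matrix of a smooth curve of genus two, the theta
divisor is the curve itself, and $m=1$. We also have $m=1$ for a
non-hyperelliptic curve of genus three \cite[Chapter 11]{BL}. These give optimal
families for $d=2$ and $d=3$.

(c) Let $\Lambda\subset\C^4$ be the lattice $E_8$, with the complex structure
given by an automorphism of square $-1$. It is symplectic, so $a\Lambda$ gives a
frame for every $a<1$. The associated abelian fourfold has vanishing thetanulls
\cite{Bv}, and hence $m\ge2$. Its condition number is therefore at least of
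order $\delta^{-2}$. Near the critical density it is less stable than a generic
symplectic lattice, although $E_8$ is the densest lattice packing in $\R^8$.

\begin{thebibliography}{99}
\bibitem{AM} A. Andreotti and A. L. Mayer, On period relations for abelian
integrals on algebraic curves, Ann. Scuola Norm. Sup. Pisa 21 (1967).
\bibitem{AFK} G. Ascensi, H. G. Feichtinger and N. Kaiblinger, Dilation of the
Weyl symbol and Balian--Low theorem, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, Twice-Ramanujan
sparsifiers, SIAM J. Comput. 41 (2012).
\bibitem{Ba} G. Battle, Heisenberg proof of the Balian--Low theorem, Lett.
Math. Phys. 15 (1988).
\bibitem{Be} R. Beals, Characterization of pseudodifferential operators and
applications, Duke Math. J. 44 (1977).
\bibitem{Bv} A. Beauville, Abelian varieties associated to Gaussian lattices,
Clay Math. Proc. 18 (2013).
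\bibitem{BES} J. Bellissard, A. van Elst and H. Schulz-Baldes, The
noncommutative geometry of the quantum Hall effect, J. Math. Phys. 35 (1994).
\bibitem{BL} C. Birkenhake and H. Lange, \emph{Complex Abelian Varieties},
2nd ed., Springer, 2004.
\bibitem{BGL} A. Borichev, K. Gr\"ochenig and Yu. Lyubarskii, Frame constants
of Gabor frames near the critical density, J. Math. Pures Appl. 94 (2010).
\bibitem{Fo} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton
University Press, 1989.
\bibitem{Gr1} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis},
Birkh\"auser, 2001.
\bibitem{Gr2} K. Gr\"ochenig, Time-frequency analysis of Sj\"ostrand's class,
Rev. Mat. Iberoam. 22 (2006).
\bibitem{Gr3} K. Gr\"ochenig, Multivariate Gabor frames and sampling of entire
functions of several variables, Appl. Comput. Harmon. Anal. 31 (2011).
\bibitem{Gr4} K. Gr\"ochenig, The mystery of Gabor frames, J. Fourier Anal.
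Appl. 20 (2014).
\bibitem{GHOR} K. Gr\"ochenig, A. Haimi, J. Ortega-Cerd\`a and J. L. Romero,
Strict density inequalities for sampling and interpolation in weighted spaces
of holomorphic functions, J. Funct. Anal. 277 (2019).
\bibitem{GL} K. Gr\"ochenig and Yu. Lyubarskii, Sampling of entire functions of
several complex variables on a lattice and multivariate Gabor frames, Complex
Var. Elliptic Equ. 65 (2020).
\bibitem{JL} M. S. Jakobsen and J. Lemvig, Density and duality theorems for
regular Gabor frames, J. Funct. Anal. 270 (2016).
\bibitem{JP} Z. Jiang and G. Pareschi, Cohomological rank functions on abelian
varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Ko} J. Koll\'ar, \emph{Shafarevich Maps and Automorphic Forms},
Princeton University Press, 1995.
\bibitem{LW} F. Luef and X. Wang, Gaussian Gabor frames, Seshadri constants and
generalized Buser--Sarnak invariants, Geom. Funct. Anal. 33 (2023).
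\bibitem{Ly} Yu. Lyubarskii, Frames in the Bargmann space of entire functions,
Adv. Soviet Math. 11 (1992).
\bibitem{Se} K. Seip, Density theorems for sampling and interpolation in the
Bargmann--Fock space I, J. Reine Angew. Math. 429 (1992).
\bibitem{SW} K. Seip and R. Wallst\'en, Density theorems for sampling and
interpolation in the Bargmann--Fock space II, J. Reine Angew. Math. 429 (1992).
\bibitem{SV} R. Smith and R. Varley, Multiplicity $g$ points on theta divisors,
Duke Math. J. 82 (1996).
\end{thebibliography}
\end{document}
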